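\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\class}[1]{\mathbf{#1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Rot}{\mathrm{Rot}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\Core}{\mathsf{Core}}
\newcommand{\Frac}{\mathsf{Frac}}
\newcommand{\Round}{\mathsf{Round}}
\newcommand{\Mark}{\mathsf{Mark}}
\newcommand{\Heavy}{\mathsf{Heavy}}

\title{Symmetry Breaking by Repeated Squaring:\\
Maximal Matching in Nearly Logarithmic Space}
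\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a maximal matching in an arbitrary $n$-vertex graph can be found
deterministically in space $O(\log n\cdot(\log\log n)^2)$. To our knowledge, the
best earlier bound was $O(\log^2 n)$, a consequence of Luby's parallel algorithm
(SICOMP 1986). We also obtain a factor-$2$ approximation for vertex cover, with
polynomially bounded weights, in space $O(\log n\cdot\log\log n)$.

The method comes from the small-space Laplacian solver of Murtagh, Reingold,
Sidford, and Vadhan (FOCS 2017): square repeatedly, sparsify with expanders at
every level, and let all levels share one vertex register through rotation maps.
We apply it to the error of a matching algorithm, first to compute a fractional
matching to inverse-polynomial accuracy and then to derandomize a version of the
R\"odl nibble.
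\end{abstract}

\section{Introduction}

\subsection{The Space Complexity of Maximal Matching}

A matching is \emph{maximal} if every edge of the graph has a matched endpoint.
The greedy algorithm finds one in linear time, but it has to remember which
vertices are taken. Its particular output is unlikely to be computable in very
small space. Computing the lexicographically first maximal matching is complete
for comparator circuits, and hence hard for $\class{NL}$~\cite{MS92}. Maximum
matching is $\class{NL}$-hard as well~\cite{CSV84}. For either problem, space
$o(\log^2 n)$ would improve Savitch's theorem.

No such obstacle is known when any maximal matching will do. This is one of the
basic symmetry-breaking tasks of parallel and distributed computing, and several
polylogarithmic-time algorithms were found for it in the
1980s~\cite{KW85,Lub86,ABI86,II86}. Luby's algorithm places it in
$\class{NC}^2$, and so in deterministic space $O(\log^2 n)$~\cite{Bor77}.
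Logarithmic space is known for restricted inputs, such as graphs of bounded
degree~\cite{BRS21}; see also~\cite{Tan07,DKM16} for the study of approximation
in logarithmic space. For general graphs we know of no improvement on
$O(\log^2 n)$ in the forty years since.

That bound has two separate causes. Luby's algorithm has $\Theta(\log n)$ rounds,
and a recursive simulation stores a vertex name for each of them. Each round also
needs its own $\Theta(\log n)$-bit seed. The recently announced equality
$\class{L}=\class{BPL}$~\cite{Ope26} does not directly address either cause: the
simulation is not in logarithmic space to begin with, and it reads its random
bits many times.

\subsection{Our Work}

We remove both costs and compute a maximal matching in nearly logarithmic space.

Murtagh, Reingold, Sidford, and Vadhan~\cite{MRSV17} met the same two
difficulties in the parallel Laplacian solver of Peng and Spielman~\cite{PS14}.
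Building on~\cite{Rei08,RV05}, they overcame both with one idea. Replacing a
complete graph at each vertex by an expander gives a \emph{spectral}
approximation, so it can stand in for random sampling. The result is also sparse
and can be walked in both directions, so a level of recursion stores a short edge
label instead of a vertex name.

We use this idea for a problem that is neither linear nor approximate. What makes
it useful here is that a spectral approximation is accurate for every vector. In
particular, it is accurate for the vector of vertices that an algorithm leaves
unmatched \emph{after} it has seen the sparse graph.

\subsection{Parallel and local matching algorithms}

Several of our ingredients have close relatives in other models. Computing a
fractional matching and then rounding it is standard in deterministic distributed
algorithms~\cite{HKP01,Fis20}. Partitioning the vertices at random and matching
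within each part is the basis of round compression~\cite{CLMMOS18}. Ghaffari and
Uitto~\cite{GU19} recursively halve a sequence of rounds and sparsify each half,
and our recursions have the same shape. Their local computation algorithms, and
the later one of Ghaffari~\cite{Gha22}, are randomized and bound the number of
probes rather than the total of memory and seed length.

Our rounding procedure is a form of R\"odl's nibble~\cite{Rod85}, including the
familiar device of equalizing probabilities with extra coin flips
(see~\cite{MR02}). It recycles seeds with expanders in the manner of Impagliazzo,
Nisan, and Wigderson~\cite{INW94}. Trifonov~\cite{Tri08} gave an earlier
conversion of a parallel algorithm into a nearly logarithmic-space one, for
undirected connectivity.

\subsection{Main Result}

\begin{theorem}\label{thm:main}
A maximal matching in a given $n$-vertex graph can be computed deterministically
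in space
\[
O\left(\log n\cdot(\log\log n)^2\right).
\]
\end{theorem}

The graph need not be bipartite, and its degrees are unrestricted. The running
time implied by the theorem is $n^{O((\log\log n)^2)}$. We do not prove that
$O(\log n)$ space suffices, and the proof does not cover maximal independent sets
in general graphs. Further consequences appear in Section~\ref{sec:cor}.

\subsection{Techniques}

Suppose that a matching algorithm leaves an $\epsilon$ fraction of the problem
unsolved. Running it again on what remains should leave about $\epsilon^2$. After
$\log\log n+O(1)$ such squarings the error is $1/\poly(n)$. Suppose also that an
algorithm with error $\epsilon$ only ever has to work on graphs of degree
$\poly(1/\epsilon)$. With rotation maps, it can then visit a neighbor and return
using $O(\log(1/\epsilon))$ bits. The space $S(\epsilon)$ satisfies, roughly,
\begin{equation}\label{eq:idea}
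S(\epsilon^2)\le 2S(\epsilon)+O(\log(1/\epsilon)+\log\log n),
\end{equation}
which gives $S(1/\poly(n))=O(\log n\cdot\log\log n)$.

The difficulty is to justify the second supposition. A maximal matching of a
sparse subgraph may leave a constant fraction of the original edges uncovered.
Sampling the subgraph with limited independence does not obviously help, since
the unmatched set depends on the sample.

For \emph{fractional} matchings, the sparse graph does not have to be a subgraph.
We use the zig-zag product~\cite{RVW02}, which splits each vertex into copies that
share its capacity. A fractional matching of the product projects to one of the
original graph. We measure its error by the quadratic form $\sum_{uv}r_ur_v$,
where $r_v$ is the unused fraction of the capacity of $v$. Spectral approximation
shows that projection preserves this error, however the fractional matching was
chosen. This gives~\eqref{eq:idea} with no randomness.

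Rounding must then lose only an $\epsilon$ fraction. We obtain this by a second
use of~\eqref{eq:idea}. In a graph of large maximum degree $\Delta$, we want a
random matching that contains each edge with probability almost $1/\Delta$. We
hash the vertices into bins and solve the problem within each bin, with error
$\theta$. We then adjust the outcome so that every vertex stays available with
probability very close to $\theta$. If the bins used independent seeds, the
available vertices would induce a graph of degree about $\theta\Delta$, and a
second pass would bring the error to about $\theta^2$. The analysis only looks at
two bins at a time, so the seeds can be correlated through an expander. The seed
length then obeys~\eqref{eq:idea} too.

Together, the two procedures reduce the maximum degree from $\Delta$ to
$\sqrt\Delta$. Doing this $O(\log\log n)$ times proves the theorem.

\section{Preliminaries}

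Throughout, $n$ is the number of vertices of the input graph, and we write
$L=\lceil\log\log n\rceil$. We assume that $n$ is larger than a suitable
constant. Logarithms are in base $2$, and $x=y\pm z$ means $|x-y|\le z$. For a
matching $M$ in $G$, let $G-M$ be the subgraph induced by the unmatched vertices.
Thus $M$ is maximal exactly when $G-M$ has no edges.

\subsection{Rotation maps}

A \emph{port graph} is a loopless multigraph in which each vertex $v$ has ports
numbered $1,\dots,d_v$. An edge occupies one port at each endpoint, and the
remaining ports are \emph{unused}. Following~\cite{RVW02}, we write
$\Rot(v,a)=(u,a')$ if an edge occupies port $a$ of $v$ and port $a'$ of $u$.
Unless we say otherwise, the ports of a simple graph are numbered in the order of
the neighbors' names.

\subsection{Fractional matchings}

\begin{definition}
An \emph{instance} is a port graph $G$ in which every $d_v$ is a power of two,
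together with a dyadic rational \emph{capacity} $b_v\in(0,1]$ for each vertex. Its
volume is $\vol(G)=\sum_v d_v$. A \emph{fractional matching} assigns a weight
$x_e\ge0$ to each edge so that every \emph{slack}
\[
r_v=1-\frac1{b_v}\sum_{e\ni v}x_e
\]
is nonnegative. Its \emph{potential} is $\Phi(x)=\sum_{e=uv}r_ur_v$. It is
\emph{$(\alpha,\beta)$-good} if
\[
\Phi(x)\le\alpha\cdot\vol(G)
\qquad\text{and}\qquad
x_e\le\beta\cdot b_v/d_v\ \text{ whenever } v\in e.
\]
\end{definition}

The first condition says that most edges have a nearly saturated endpoint. The
second says that the weight is spread out, which we will need for rounding.

\subsection{Pseudorandom objects}

We use three standard constructions. Their derivations are recalled in
Appendix~\ref{app:tools}. Here $J$ is the square matrix that replaces each entry
of a vector by the average entry.

\begin{lemma}\label{lem:expander}
For each $\lambda\in(0,1/2]$ there is a power of two
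$c(\lambda)\le\poly(1/\lambda)$ with the following property. For every $t\ge0$
there is a $c(\lambda)$-regular undirected multigraph on $2^t$ vertices, possibly
with loops, whose transition matrix $W$ satisfies $\|W-J\|\le\lambda$. Its
rotation map is computable in space $O(t+\log(1/\lambda))$.
\end{lemma}

A random string is \emph{$\lambda$-biased} if $|\E(-1)^\chi|\le\lambda$ for every
parity $\chi$ of a nonempty set of its bits.

\begin{lemma}\label{lem:bias}
A $\lambda$-biased string $o\in\{0,1\}^t$ can be generated from
$O(\log(t/\lambda))$ random bits, and each bit of $o$ can be computed in that much
space. If $z$ is uniform and independent of $o$, then for all
$f,f':\{0,1\}^t\to[0,1]$,
\[
\E_z\bigl|\E_of(z\oplus o)-\E f\bigr|\le\lambda
\qquad\text{and}\qquad
\bigl|\E[f'(z)f(z\oplus o)]-\E f'\cdot\E f\bigr|\le\lambda .
\]
\end{lemma}

\begin{lemma}\label{lem:hash}
For positive integers $K,B$ and $\delta\in(0,1/2]$, there is a random function $h$
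from $O(\log n)$-bit names to $[B]$ with the following properties. Its values on
any set of at most $K$ names are within total variation distance $\delta$ of a
$4$-wise independent family of uniform variables. Its seed length, and the space
needed to evaluate it given read-only access to a name, are
$O(\log(KB/\delta)+L)$.
\end{lemma}

We call this a \emph{$(K,B,\delta)$-hash function}. The name of an edge in a simple
graph is the sorted pair of the names of its endpoints.

\section{Main Theorem and Approach}

Theorem~\ref{thm:main} follows by iterating our main technical result.

\begin{theorem}\label{thm:degree}
There is a constant $\Delta_0$ and a deterministic algorithm, running in space
$O(\log n\cdot\log\log n)$, that does the following. Given a simple graph $G$ on
at most $n$ vertices with maximum degree $\Delta\ge\Delta_0$, it outputs a
matching $M$ such that $G-M$ has maximum degree at most $\sqrt\Delta$.
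\end{theorem}

Section~\ref{sec:frac} defines procedures $\Frac_i$ that find fractional matchings
with error $2^{-\Omega(2^i)}$. Section~\ref{sec:round} defines rounding procedures
$\Round_i$ with error of the same form. It then combines the two into a randomized
procedure that covers most of the edges at high-degree vertices. These two
sections deal only with correctness. Memory and seed length are bounded in
Section~\ref{sec:space}, and in Section~\ref{sec:proof} we repeat the combined
procedure and search through its seeds.

\section{Fractional Matchings by Sparsified Squaring}\label{sec:frac}

We first show how to reduce the number of ports per vertex.

\begin{definition}\label{def:zigzag}
Let $G$ be an instance and let $c=c(\lambda)$. For each vertex $v$, let $H_v$ be
the expander of Lemma~\ref{lem:expander} on the vertex set $[d_v]$. The vertices
of the instance $Z_\lambda(G)$ are the ports $(v,a)$ of $G$. The vertex $(v,a)$
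has capacity $b_v/d_v$ and $c^2$ ports, indexed by $(j,k)\in[c]^2$. The rotation
map on $((v,a),(j,k))$ is computed as follows.
\begin{enumerate}
\item Let $(a_1,j')=\Rot_{H_v}(a,j)$.
\item If port $a_1$ of $v$ is unused, then the port $(j,k)$ is unused. Otherwise
let $(u,a_2)=\Rot_G(v,a_1)$.
\item Let $(a_3,k')=\Rot_{H_u}(a_2,k)$, and output $((u,a_3),(k',j'))$.
\end{enumerate}
\end{definition}

This is the zig-zag product of~\cite{RVW02}, allowing irregular graphs and unused
ports. Running the steps backwards shows that the map is an involution on the
used ports. An edge of $Z_\lambda(G)$ \emph{lies above} the edge of $G$ crossed in
step 2. Exactly $c^2$ edges lie above each edge of $G$, one for each pair
$(j',k)$.

\begin{lemma}\label{lem:zigzag}
Let $x'$ be any $(\alpha,\beta)$-good fractional matching of $Z_\lambda(G)$. Let
$x_e$ be the total $x'$-weight of the edges above $e$. Then $x$ is an
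$(\alpha+\lambda,\beta)$-good fractional matching of $G$.
\end{lemma}

\begin{proof}
Let $\rho$ be the vector of slacks of $x'$, indexed by the ports of $G$. The total
weight at $v$ is the sum of the weights at its $d_v$ copies, and the copies have
equal capacities. So $r_v$ is the average of $\rho_{(v,a)}$ over $a$, and in
particular it is nonnegative. If $v\in e$, then
\[
x_e\le c^2\cdot\beta\cdot\frac{b_v/d_v}{c^2}=\beta b_v/d_v .
\]

Let $\Pi$ be the $0/1$ matrix that exchanges the two ports of each edge of $G$ and
is zero on unused ports. It is symmetric, and $\|\Pi\|\le1$. Let $\tilde W$ be
block diagonal with the transition matrices of the graphs $H_v$ as its blocks,
and let $\tilde J$ have a block $J$ in place of each of these. The adjacency
matrix of $Z_\lambda(G)$ is $c^2\tilde W\Pi\tilde W$, so
\[
\Phi(x')=\frac{c^2}{2}\,\rho^{\intercal}\tilde W\Pi\tilde W\rho,
\qquad
\Phi(x)=\frac12\,\rho^{\intercal}\tilde J\Pi\tilde J\rho .
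\]
We have $\|\tilde W\Pi\tilde W-\tilde J\Pi\tilde J\|\le2\lambda$ and
$\|\rho\|_2^2\le\vol(G)$. Since $\vol(Z_\lambda(G))=c^2\vol(G)$,
\[
\Phi(x)\le\Phi(x')/c^2+\lambda\vol(G)\le(\alpha+\lambda)\vol(G).\qedhere
\]
\end{proof}

Next we square the error. Let $\alpha\le1/2$ be a power of two, and let $x$ be an
$(\alpha,\beta)$-good fractional matching of $G$ with slacks $r_v$. Put
$N=\alpha^{-2}$. The \emph{residual instance} $\tilde G$ has the same vertices as
$G$, and is defined as follows.
\begin{itemize}
\item Each edge $e=uv$ is replaced by $m_e=\lfloor Nr_ur_v\rfloor$ parallel
copies.
\item The capacity of $v$ is $b_vr_v$. If $r_v=0$, then $v$ is isolated in
$\tilde G$ and we give it capacity $1$ instead.
\item The number $\tilde d_v$ of ports at $v$ is the least power of two that is at
least $\max\{\sum_{e\ni v}m_e,\ \alpha Nd_v\}$. The copies of the edges occupy the
first ports, in the order inherited from $G$.
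\end{itemize}
Note that $\tilde d_v\le Nd_v$.

\begin{lemma}\label{lem:square}
Let $\tilde x$ be an $(\alpha,\beta)$-good fractional matching of $\tilde G$. Let
$y_e$ be $x_e$ plus the total $\tilde x$-weight of the copies of $e$. Then $y$ is a
$(6\alpha^2,2\beta/\alpha)$-good fractional matching of $G$.
\end{lemma}

\begin{proof}
If $\tilde r_v$ is the slack of $v$ under $\tilde x$, then its slack under $y$ is
$r_v\tilde r_v\ge0$. Since $\alpha Nd_v$ is a power of two,
\[
\vol(\tilde G)\le\sum_v\Bigl(2\sum_{e\ni v}m_e+\alpha Nd_v\Bigr)
\le4N\Phi(x)+\alpha N\vol(G)\le5\alpha N\vol(G).
\]
Using $r_ur_v\le(m_e+1)/N$ for $e=uv$, we get
\[
\Phi(y)\le\frac{\Phi(\tilde x)+|E(G)|}{N}
\le5\alpha^2\vol(G)+\alpha^2\vol(G).
\]
Finally, for $v\in e$, there are at most $N$ copies of $e$, and each has weight at
most $\beta b_v/(\alpha Nd_v)$. Hence $y_e\le(\beta+\beta/\alpha)b_v/d_v$.
\end{proof}

Let $\alpha_i=2^{-2^i-5}$, so that $\alpha_{i+1}=32\alpha_i^2$. We define two
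families of procedures. The procedure $\Core_i$ accepts instances with at most
$c(\alpha_i)^2$ ports per vertex, and $\Frac_i$ accepts every instance.
\begin{itemize}
\item $\Core_0$: Let $d=c(\alpha_0)^2$, a constant. Start with $x=0$. For $6d$
rounds, simultaneously increase the weight of every edge $uv$ by
$\min\{b_ur_u,b_vr_v\}/d$.
\item $\Frac_i$: Run $\Core_i$ on $Z_{\alpha_i}(G)$, and project the result as in
Lemma~\ref{lem:zigzag}.
\item $\Core_{i+1}$: Run $\Frac_i$ on $G$. Form the residual instance with
$\alpha=2\alpha_i$, run $\Frac_i$ on it, and add the two results as in
Lemma~\ref{lem:square}.
\end{itemize}

\begin{proposition}\label{prop:frac}
The output of $\Frac_i$ is $(2\alpha_i,\beta_i)$-good, where
$\beta_i=2^{O(2^i)}$.
\end{proposition}

\begin{proof}
Let $\beta_0=d$ and $\beta_{i+1}=\beta_i/\alpha_i$. By Lemma~\ref{lem:zigzag}, it
is enough to show that the output of $\Core_i$ is $(\alpha_i,\beta_i)$-good.

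In $\Core_0$, a vertex has at most $d$ edges, so its slack never becomes negative.
In each round, the endpoint of $uv$ with the smaller remaining capacity loses at
least a $1/d$ fraction of it. At the end, therefore,
$r_ur_v\le(1-1/d)^{6d}\le\alpha_0$ for every edge. Also
$x_e\le b_v\le d\cdot b_v/d_v$ for $v\in e$.

For the inductive step, both calls to $\Frac_i$ return $(2\alpha_i,\beta_i)$-good
solutions. By Lemma~\ref{lem:square}, the output of $\Core_{i+1}$ is
$(24\alpha_i^2,\beta_i/\alpha_i)$-good.
\end{proof}

\section{Derandomized Rounding}\label{sec:round}

All graphs to be rounded in this section are simple. Each randomized procedure
outputs a matching for \emph{every} value of its seed, and probabilities are taken
over a uniform seed.

\subsection{Two sampling steps}

Given a graph of maximum degree at most $D$, the procedure $\Mark_D$ applies a
$(2D,\,4D,\,1/(8D^2))$-hash function to the edges and marks those with value $1$.
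It outputs the marked edges that share no endpoint with another marked edge. By
pairwise independence and a union bound, each edge is output with probability at
least
\begin{equation}\label{eq:mark}
\frac1{4D}\Bigl(1-\frac{2(D-1)}{4D}\Bigr)-\frac1{8D^2}=\frac1{8D}.
\end{equation}

The second step lowers the degree. Let $\eta\le1/8$, let $D\ge\eta^{-3}$ be an
integer, and let $H$ have maximum degree at most $\Delta$, where
$\Delta\ge D/\eta$. To \emph{thin $H$ from $\Delta$ to $D$}, put
$B=\lceil(1+2\eta)\Delta/D\rceil$, and assign the vertices to $B$ \emph{bins} with
a $(\lceil2\Delta\rceil,B,\eta/\Delta)$-hash function. Keep an edge if its
endpoints are in the same bin and each of them has at most $D$ neighbors in that
bin. Keep all the vertices. The thinned graph always has maximum degree at most
$D$.

\begin{lemma}\label{lem:thin}
Each edge is kept with probability at least $(1-6\eta)D/\Delta$. Any two distinct
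vertices share a bin with probability at most $2D/\Delta$.
\end{lemma}

\begin{proof}
Whether $uv$ is kept depends on the bins of at most $2\Delta$ vertices. Suppose
first that these are exactly $4$-wise independent, and condition on $u$ and $v$
lying in a given bin. The number of other neighbors of $u$ in this bin is a sum of
pairwise independent indicators. Its mean is at most $\Delta/B\le(1-\eta)D$, and
its variance is at most $D$. By Chebyshev's inequality, it reaches $D$ with
probability at most $1/(\eta^2D)\le\eta$. The same holds for $v$.

Since $B\le(1+3\eta)\Delta/D$, the edge is kept with probability at least
$(1-2\eta)/B\ge(1-5\eta)D/\Delta$. Using the actual hash function costs at most
$\eta/\Delta$ more. Two vertices share a bin with probability at most
$1/B+\eta/\Delta\le2D/\Delta$.
\end{proof}

\subsection{Squaring the rounding error}

Define
\[
\theta_i=\frac{16}{17}\Bigl(\frac{119}{128}\Bigr)^{2^i},
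\qquad \eta_i=2^{-9\cdot2^i},
\qquad D_i=\eta_i^{-5}.
\]
Then $\theta_0=7/8$, $\theta_{i+1}=\frac{17}{16}\theta_i^2$, and $D_{i+1}=D_i^2$.
Also $\theta_i\ge(7/8)^{2^i}$, which gives $224\eta_i\le\theta_i^2$. Hence
\begin{equation}\label{eq:theta}
\theta_i^2+14\eta_i\le\theta_{i+1}.
\end{equation}

We construct procedures $\Round_i$ with the following guarantee.

\begin{proposition}\label{prop:round}
On a graph of maximum degree at most $D_i$, the matching output by $\Round_i$
contains each edge with probability at least $(1-\theta_i)/D_i$.
\end{proposition}

Let $\Round_0=\Mark_{D_0}$. To define $\Round_{i+1}$, write $\theta,\eta,D$ for
$\theta_i,\eta_i,D_i$, and set
\[
\Delta=D^2,\qquad \Delta'=(\theta+\eta)\Delta,\qquad
\mu=\frac{1-\theta}{D},\qquad \lambda=D^{-5}.
\]
Let $\varphi(p)=\min\{1,\mu/p\}$, with $\varphi(0)=1$. On a graph $H$ of maximum
degree at most $\Delta$, the procedure is as follows.

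\begin{enumerate}
\item \emph{Thin.} Thin $H$ from $\Delta$ to $D$, obtaining $B$ bins and a graph
$H_1$.

\item \emph{Equalize.} This step defines a variant of $\Round_i$ on $H_1$, and
makes no random choices. For a seed $z$ of $\Round_i$, let $I_e(z)$ indicate
whether $\Round_i$ outputs the edge $e$ of $H_1$. Put
\[
\tilde p_e(z)=\E_o\,I_e(z\oplus o),
\]
where $o$ is the $\lambda$-biased string of Lemma~\ref{lem:bias}. An
\emph{extended seed} is a string $y=(z,\tau,\tau')$, where $\tau$ and $\tau'$ are
multiples of $\lambda$ in $[0,1)$. Let
\[
M(y)=\{e: I_e(z)=1\text{ and }\tau<\varphi(\tilde p_e(z))\}.
\]
Let $f_v=1-\mu\deg_{H_1}(v)$, and note that $f_v\ge\theta$. Call $v$
\emph{available under $y$} if $M(y)$ leaves $v$ unmatched and $\tau'<\theta/f_v$.

\item \emph{First pass.} Choose a uniform extended seed $y$. Independently, choose
a $\lambda$-biased string $(g_1,\dots,g_B)$, where each block has the length of
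$y$. Bin $a$ uses the extended seed $y\oplus g_a$. Let $M_1$ be the union, over all
$a$, of the edges of $M(y\oplus g_a)$ inside bin $a$. Let $A_v$ indicate whether
$v$ is available under the seed of its bin.

\item \emph{Second pass.} Let $Y_v$ be the sum of $A_u$ over the neighbors $u$ of
$v$ in $H$. Let $H'$ be the subgraph of $H$ induced by the vertices with $A_v=1$
and $Y_v\le\Delta'$. Using fresh random bits, thin $H'$ from $\Delta'$ to $D$ and
run $\Round_i$ on the result, obtaining $M_2$. Output $M_1\cup M_2$.
\end{enumerate}

Both thinning steps use the parameter $\eta$, and both are allowed because
$\Delta\ge D/\eta$ and $\Delta'\ge\eta D^2\ge D/\eta$. Every edge of $H_1$ lies
inside a bin, so $M_1$ is a matching. The vertices of $H'$ are unmatched by $M_1$,
so the output is a matching too.

\begin{proof}[Proof of Proposition~\ref{prop:round}]
The case $i=0$ is~\eqref{eq:mark}. Assume the claim for $i$.

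\emph{Equalization.} Fix the hash function of step 1, and let $y$ be uniform. For
an edge $e$ of $H_1$, let $p_e=\E_zI_e(z)$. By induction $p_e\ge\mu$, so
$p_e\varphi(p_e)=\mu$. The function $\varphi$ has Lipschitz constant
$1/\mu\le8D$, and Lemma~\ref{lem:bias} gives
$\E_z|\tilde p_e(z)-p_e|\le\lambda$. The discreteness of $\tau$ contributes an
error of at most $\lambda$. Therefore
\begin{equation}\label{eq:marginal}
\Pr_y[e\in M(y)]=\mu\pm(8D+1)\lambda=\mu\pm D^{-3}.
\end{equation}
Summing over the at most $D$ edges at $v$ shows that $v$ is unmatched with
probability $f_v\pm D^{-2}$. Since $\tau'$ is independent of $M(y)$,
\begin{equation}\label{eq:avail}
\Pr_y[v\text{ is available under }y]=\theta\pm2D^{-2}.
\end{equation}
We stress that this holds for every vertex and for every outcome of step 1.

\emph{First pass.} The seed of each bin is uniform. By Lemma~\ref{lem:thin}
and~\eqref{eq:marginal}, every edge $e$ of $H$ satisfies
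\begin{equation}\label{eq:first}
\Pr[e\in M_1]\ge(1-6\eta)\frac D\Delta\,(\mu-D^{-3})
\ge\frac{1-\theta-7\eta}{\Delta}.
\end{equation}

\emph{The available vertices.} Fix step 1 again, and suppose that $u$ and $v$ lie
in different bins $a$ and $a'$. The seed $y\oplus g_a$ is uniform and independent
of $(g_1,\dots,g_B)$. The other seed differs from it by $g_a\oplus g_{a'}$, which
is $\lambda$-biased. Lemma~\ref{lem:bias} bounds the covariance of $A_u$ and $A_v$
by $\lambda$ in absolute value. With~\eqref{eq:avail}, this gives
\[
\bigl|\E(A_u-\theta)(A_v-\theta)\bigr|\le\lambda+4D^{-4}\le1/D .
\]
If $u$ and $v$ share a bin, the left side is at most $1$, and by
Lemma~\ref{lem:thin} this happens with probability at most $2/D$. Averaging over
step 1 as well, we conclude that for all $u\ne v$,
\begin{equation}\label{eq:cov}
\bigl|\E(A_u-\theta)(A_v-\theta)\bigr|\le3/D .
\end{equation}

Equations~\eqref{eq:avail} and~\eqref{eq:cov} imply that
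$\E A_uA_v\ge\theta^2-4/D$. Equation~\eqref{eq:cov} also implies that
\[
\E\bigl(Y_v-\theta\deg_H(v)\bigr)^2\le\Delta+3\Delta^2/D\le4\Delta^2/D .
\]
By Markov's inequality, $\Pr[Y_v>\Delta']\le4/(\eta^2D)=4\eta^3$. So every edge
$e$ of $H$ satisfies
\[
\Pr[e\in H']\ge\theta^2-4\eta^5-8\eta^3\ge\theta^2-\eta^2 .
\]

\emph{Second pass.} Conditioned on any $H'$ that contains $e$,
Lemma~\ref{lem:thin} and the induction hypothesis put $e$ in $M_2$ with
probability at least $(1-6\eta)(1-\theta)/\Delta'$. Hence
\[
\Pr[e\in M_2]\ge\frac{\theta^2-\eta^2}{\theta+\eta}\cdot
\frac{(1-6\eta)(1-\theta)}{\Delta}
\ge\frac{\theta(1-\theta)-7\eta}{\Delta}.
\]
The matchings $M_1$ and $M_2$ are disjoint. Adding~\eqref{eq:first} gives a total
of at least $(1-\theta^2-14\eta)/\Delta$, and~\eqref{eq:theta} completes the
induction.
\end{proof}

\subsection{Covering the edges at high-degree vertices}

Let $\epsilon\le1/2$ be a power of two, and put $\gamma=\epsilon/16$. Let $i$ be
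the least index with $2\alpha_i\le\gamma^2$, and let $k$ be the least index with
$\theta_k\le\gamma$. Both $2^i$ and $2^k$ are $O(\log(1/\epsilon))$. So there is an
absolute integer constant $C\ge1$ such that, for all such $\epsilon$,
\[
\beta_iD_k\le\epsilon^{-C}.
\]
Call an edge \emph{heavy} if it has an endpoint of degree greater than
$\epsilon^{-C}$. Let $\nu(G)$ denote the number of heavy edges of $G$.

Given a graph $G$ of maximum degree at most $\Delta$, the procedure
$\Heavy_\epsilon$ works as follows, where $D=D_k$.
\begin{enumerate}
\item Let $G^+$ consist of the heavy edges and their endpoints. Make it an instance
by setting $b_v=1$ and letting $d_v$ be the degree of $v$ in $G^+$, rounded up to a
power of two. Compute $x=\Frac_i(G^+)$.
\item Let $B=\lceil\Delta/\gamma\rceil$, and let $h$ be a
$(2\Delta,B,\gamma/\Delta)$-hash function on edges. \emph{Sample} each edge $e$ of
$G^+$ with $h(e)\le(1-\gamma)Dx_eB$. Let $H$ consist of the sampled edges both of
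whose endpoints meet at most $D$ sampled edges.
\item Output $M=\Round_k(H)$, using fresh random bits.
\end{enumerate}

\begin{proposition}\label{prop:heavy}
The output of $\Heavy_\epsilon$ satisfies $\E\,\nu(G-M)\le\epsilon\cdot\nu(G)$.
\end{proposition}

\begin{proof}
Let $m=\nu(G)$. Then $\vol(G^+)\le4m$, so Proposition~\ref{prop:frac} gives
$\Phi(x)\le4\gamma^2m$. A vertex of degree greater than $\epsilon^{-C}$ keeps all of
its edges in $G^+$. Every edge $e$ of $G^+$ has such an endpoint, so
$x_e\le\beta_i\epsilon^C\le1/D$.

Fix an edge $e$ of $G^+$. Suppose first that $h$ is exactly $4$-wise independent on
$e$ and the edges adjacent to it. Then $e$ is sampled with probability between
$(1-\gamma)Dx_e-\gamma/\Delta$ and $(1-\gamma)Dx_e$. Conditioned on this, the number
of other sampled edges at either endpoint has mean at most $(1-\gamma)D$ and
variance at most $D$. It reaches $D$ with probability at most
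$1/(\gamma^2D)\le\gamma$, since $D=\eta_k^{-5}$ and $\eta_k\le\theta_k\le\gamma$.
Allowing for the error of the actual hash function, we obtain
\[
\Pr[e\in H]\ge(1-3\gamma)Dx_e-2\gamma/\Delta .
\]
By Proposition~\ref{prop:round}, $\Pr[e\in M]\ge(1-4\gamma)x_e-2\gamma/\Delta$.
Summing over the edges at $v$ shows that $v$ is unmatched with probability at most
$r_v+6\gamma$.

An edge $uv$ of $G^+$ thus survives in $G-M$ with probability at most
\[
\min\{r_u,r_v\}+6\gamma\le r_ur_v/\gamma+7\gamma .
\]
Degrees only decrease, so every heavy edge of $G-M$ is such a survivor. It follows
that
\[
\E\,\nu(G-M)\le\Phi(x)/\gamma+7\gamma m\le11\gamma m\le\epsilon m.\qedhere
\]
\end{proof}

\section{Space Complexity}\label{sec:space}

We now bound the memory and seed length of the procedures above. All indices $i$
in this section satisfy $2^i=O(\log n)$, and all degrees are at most $\poly(n)$.

\subsection{Model of computation}

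Our machines have a read-only input, a write-only output, and work tapes, of which
only the last count as space. To avoid paying for a vertex name at each level of
recursion, we describe the procedures in the following form.

\begin{definition}
Let $G$ be a port graph in which each vertex carries a \emph{record} of
$\polylog(n)$ bits. A \emph{local algorithm} controls one pebble on $G$. It may
read a specified bit of the record under the pebble. It may also name a port; if
that port is in use, the pebble crosses the edge and the algorithm learns the port
of arrival. The algorithm must halt with the pebble at its starting vertex. Its
\emph{cost} is the number of bits of memory it uses, not counting the position of
the pebble.
\end{definition}

A record holds the number of ports and, where needed, the name of the vertex, its
capacity, and a seed. The seed is the same throughout each connected component. A
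local algorithm outputs a matching or a fractional matching by returning any
requested bit of the value on any requested port of its starting vertex. On an
explicitly given graph, a local algorithm of cost $s$ can be simulated in space
$O(s+\log n)$. The simulator stores the seed once and keeps the pebble in a single
register.

Fix $w\ge L$, and suppose that each vertex has $2^{O(w)}$ ports. A \emph{rule} is
an $O(w)$-space computation with read-only access to a ball of constant radius
around a vertex. The ball is presented as a tree of port sequences. At each of its
vertices, the rule can read the record and the outputs of certain local
algorithms, called its \emph{subroutines}, on arguments of $O(w)$ bits.

The next lemma is the rotation-map argument of~\cite{Rei08,RV05,MRSV17}, in the
form we need. It is important that $s$ and $s'$ appear with coefficient one.

\begin{lemma}\label{lem:compose}
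Consider a rule on $G$ whose subroutines have cost at most $s$.
\begin{enumerate}
\item The output of the rule is computed by a local algorithm of cost $s+O(w)$.
\item Let $G'$ be a port graph whose vertices are pairs $(v,a)$, where $v$ is a
vertex of $G$ and $a$ has $O(w)$ bits. Suppose that the rule computes the records
and the rotation map of $G'$, specifying the new first coordinate by a walk of
constant length from $v$. Then a local algorithm of cost $s'$ on $G'$ can be run on
$G$ at cost $s'+s+O(w)$.
\end{enumerate}
\end{lemma}

\begin{proof}
To supply one bit to the rule, walk to the relevant vertex, storing the constantly
many ports of arrival. Read the bit, or call the subroutine, and then walk back.
Only one subroutine call is active at a time, and its memory is reused. This proves
the first part.

For the second, represent a pebble at $(v,a)$ by a pebble at $v$ and a register
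holding $a$. Answer each operation on $G'$ by the first part. If the operation is a
move, then follow the specified walk, update $a$, and discard the walk. The
algorithm on $G'$ returns to its starting vertex, so the pebble on $G$ does too.
\end{proof}

Within a rule we can compare, add, and multiply numbers of $\polylog(n)$ bits, and
we can add up $2^{O(w)}$ of them. These operations need space logarithmic in the
length of their input (see~\cite{HAB02}), which here is $O(w)$. As usual, a
constant number of them can be composed by recomputing bits on demand. Quotients
will only be used in comparisons, which we perform by cross-multiplying.

\subsection{Computing the fractional matching}

\begin{proposition}\label{prop:fraccost}
On an instance with at most $d$ ports per vertex and capacities of $\polylog(n)$
bits, $\Frac_i$ is a local algorithm of cost $O(\log d+2^iL)$.
\end{proposition}

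\begin{proof}
We first check that the numbers stay short. All weights and capacities are obtained
by addition, subtraction, taking minima, and division by powers of two. In
particular, the residual capacity $b_vr_v$ equals $b_v-\sum_{e\ni v}x_e$. Let $p_i$
bound the number of binary places that $\Core_i$ adds to those of its input
capacities. Then $p_0=O(1)$ and $p_{i+1}\le2p_i+O(2^i)$. So all arithmetic is exact
and involves numbers of $\polylog(n)$ bits.

The procedure $\Core_0$ is a rule without subroutines, and has cost $O(L)$.
Definition~\ref{def:zigzag} and the projection in Lemma~\ref{lem:zigzag} are rules
with $w=O(\log d+2^i+L)$. By Lemma~\ref{lem:compose},
\begin{equation}\label{eq:fraccost}
\cost(\Frac_i)\le\cost(\Core_i)+O(\log d+2^i+L).
\end{equation}

Now consider $\Core_{i+1}$. Its input and its residual instance both have
$2^{O(2^i)}$ ports per vertex, so we take $w=O(2^i+L)$. The records and rotation map
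of the residual instance are given by a rule whose subroutine is the first call to
$\Frac_i$. Indeed, $m_e$ can be found by trying each of its $N+1$ possible values,
and the port numbers are prefix sums of the $m_e$. We run the second call to
$\Frac_i$ through Lemma~\ref{lem:compose}, and add the two results by one more
rule. Using~\eqref{eq:fraccost} for both calls,
\[
\cost(\Core_{i+1})\le2\cost(\Core_i)+O(2^i+L).
\]
Hence $\cost(\Core_i)=O(2^i(i+L))=O(2^iL)$, and~\eqref{eq:fraccost} gives the
claim.
\end{proof}

\subsection{Computing the rounding}

\begin{proposition}\label{prop:roundcost}
The procedure $\Round_i$ is a local algorithm whose cost and seed length are both
$O(2^iL)$.
\end{proposition}

\begin{proof}
Let $s_i$ be the seed length. For constant $D$, the procedure $\Mark_D$ is a rule
without subroutines, so $s_0$ and $\cost(\Round_0)$ are $O(L)$.

Consider $\Round_{i+1}$, and let $w=O(2^i+L)$. Its seed consists of two hash
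functions, the extended seed $y$, the seed for $(g_1,\dots,g_B)$, and one more seed
for $\Round_i$. Each hash function takes $O(w)$ bits, and $y$ takes $s_i+O(w)$ bits.
By induction $s_i\le\polylog(n)$, so the string $(g_1,\dots,g_B)$ has length
$2^{O(w)}$, and its seed takes $O(w)$ bits. Thus
\[
s_{i+1}\le2s_i+O(2^i+L).
\]

The rotation map of $H_1$ is given by a rule without subroutines. Given the
$O(w)$-bit seed of $o$, so is the record that assigns to a vertex of $H_1$ the seed
$z\oplus o$, where $z$ comes from the extended seed of its bin. A pebble on $H_1$
never leaves its bin. So running $\Round_i$ on these records computes
$I_e(z\oplus o)$, and $I_e(z)$ is computed in the same way. Each has cost at most
$\cost(\Round_i)+O(w)$.

To compute $\tilde p_e(z)$, we loop over the seeds of $o$ with an $O(w)$-bit counter.
It follows that $M_1$, the indicators $A_v$, and the rotation map of the thinned
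graph in step 4 are all given by rules with these subroutines. Running $\Round_i$ on
that graph through Lemma~\ref{lem:compose} yields
\[
\cost(\Round_{i+1})\le2\cost(\Round_i)+O(2^i+L).
\]
Both recurrences solve to $O(2^i(i+L))=O(2^iL)$.
\end{proof}

\begin{corollary}\label{cor:heavycost}
For $\epsilon\ge1/n$ and graphs of maximum degree at most $\Delta$, the procedure
$\Heavy_\epsilon$ is a local algorithm whose cost and seed length are
$O(\log\Delta+L\log(1/\epsilon))$.
\end{corollary}

\begin{proof}
Take $w=O(\log\Delta+\log(1/\epsilon)+L)$. The instance $G^+$ is given by a rule, and
$H$ is given by a rule whose subroutine is $\Frac_i$ on $G^+$. The hash function has
an $O(w)$-bit seed. Now apply Lemma~\ref{lem:compose} and
Propositions~\ref{prop:fraccost} and~\ref{prop:roundcost}, recalling that $2^i$ and
$2^k$ are $O(\log(1/\epsilon))$.
\end{proof}

\section{Proof of Main Result}\label{sec:proof}

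\begin{proof}[Proof of Theorem~\ref{thm:degree}]
Set $\Delta_0=2^{2C}$. Let $q\ge1$ be the largest integer with
$2^{Cq}\le\sqrt\Delta$, and put $\epsilon=2^{-q}$. Then $\epsilon\ge1/n$,
$\epsilon^{-C}\le\sqrt\Delta$, and $\log\Delta=O(q)$.

Let $t=\lceil3\log n/q\rceil$. Run $\Heavy_\epsilon$ a total of $t$ times with
independent seeds, each time on the graph induced by the vertices that are still
unmatched. Let $M$ be the union of the resulting matchings. By
Proposition~\ref{prop:heavy},
\[
\E\,\nu(G-M)\le\epsilon^tn^2<1 .
\]
So for some sequence of seeds, $G-M$ has no heavy edge. Its maximum degree is then
at most $\sqrt\Delta$.

By Corollary~\ref{cor:heavycost}, each run has cost and seed length $O(qL)$. The
graph for the next run is given by a rule, with $w=O(q+L)$, whose subroutine is the
current run. By Lemma~\ref{lem:compose} the costs add. Thus $M$ is computed by a
local algorithm whose cost and total seed length are $O(tqL)=O(L\log n)$.

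The deterministic algorithm tries all sequences of seeds in order. For each one, it
computes the degrees of $G-M$ using $O(\log n)$ additional bits. It outputs $M$ for
the first sequence that makes all of these degrees at most $\sqrt\Delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Loops and parallel edges can be discarded in logarithmic space, so assume that $G$
is simple. Start with $M=\emptyset$. As long as $G-M$ has maximum degree at least
$\Delta_0$, apply Theorem~\ref{thm:degree} to $G-M$ and add its output to $M$. After
$j$ such stages the maximum degree is at most $n^{1/2^j}$, so there are at most $L$
stages.

In one last stage, run $\Mark_{\Delta_0}$ repeatedly on the graph of unmatched
vertices. By~\eqref{eq:mark}, each run multiplies the expected number of remaining
edges by at most $1-1/(8\Delta_0)$. After $O(\log n)$ runs this expectation is below
$1$. Each run has cost and seed length $O(L)$. As in the previous proof, we find
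seeds that leave no edge in space $O(L\log n)$. The matching is now maximal.

Each stage maps a pair $(G,M)$ to another such pair, of length bounded by a fixed
polynomial in $n$, using space $O(L\log n)$. We compose the stages in the standard
way: when a stage needs a bit of its input, we rerun the previous stage to produce
it. The space bounds add, for a total of $O(L^2\log n)$.
\end{proof}

\section{Corollaries}\label{sec:cor}

An \emph{edge dominating set} is a set of edges that meets every edge of the graph.
A maximal matching is such a set. Each edge of any other edge dominating set meets
at most two edges of the matching. Theorem~\ref{thm:main} therefore gives the
following.

\begin{corollary}
Minimum edge dominating set and minimum maximal matching can be approximated within
a factor of $2$ deterministically in space $O(\log n\cdot(\log\log n)^2)$.
\end{corollary}

For vertex cover no rounding is needed, and we save a factor of $\log\log n$. The
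argument is the primal-dual one of Bar-Yehuda and Even~\cite{BE81}.

\begin{corollary}
Given a graph with positive integer vertex weights bounded by $\poly(n)$, a vertex
cover of at most twice the minimum weight can be found deterministically in space
$O(\log n\cdot\log\log n)$.
\end{corollary}

\begin{proof}
Let $W$ be the total weight, and let $\delta=1/(W+1)$. Divide the weights by a common
power of two to obtain capacities. Pad the number of ports at each vertex to a power
of two, so that the volume is at most $2n^2$. Run $\Frac_i$ for the least $i$ with
$4\alpha_in^2\le\delta^2$. Then $2^i=O(\log n)$, and
Proposition~\ref{prop:fraccost} gives the space bound.

Since $\Phi(x)\le\delta^2$, the set $S=\{v:r_v\le\delta\}$ covers every edge. Scale $x$
back to the original units, and let $\omega(S)$ be the weight of $S$. Every vertex
cover has weight at least $\sum_ex_e$, so
\[
(1-\delta)\,\omega(S)\le2\sum_ex_e\le2\,\mathrm{OPT}.
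\]
As $\delta\,\omega(S)<1$ and the weights are integers, $\omega(S)\le2\,\mathrm{OPT}$.
\end{proof}

The rounding procedure on its own finds nearly perfect matchings in regular graphs.

\begin{corollary}
There is a constant $\kappa>0$ such that, given a simple graph with $m$ edges and
maximum degree $\Delta\ge1$, a matching of size at least
$(1-O(\Delta^{-\kappa}))\,m/\Delta$ can be found deterministically in space
$O(\log n\cdot\log\log n)$.
\end{corollary}

\begin{proof}
We may assume that $\Delta\ge D_0/\eta_0$, since otherwise the bound is trivial. Take
the largest $i$ with $D_i/\eta_i\le\Delta$, so that $2^i=\Theta(\log\Delta)$. Thin the
graph from $\Delta$ to $D_i$ and run $\Round_i$. By Lemma~\ref{lem:thin} and
Proposition~\ref{prop:round}, the expected size of the matching is at least
$(1-6\eta_i-\theta_i)m/\Delta$. By Proposition~\ref{prop:roundcost}, we can try every
seed within the stated space and keep the best one.
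\end{proof}

\appendix
\section{Proofs of Lemmas~\ref{lem:expander}, \ref{lem:bias}, and~\ref{lem:hash}}
\label{app:tools}

\begin{proof}[Proof of Lemma~\ref{lem:expander}]
For every $m$, the Margulis--Gabber--Galil graph on $\mathbb{Z}_m^2$ is $8$-regular,
and its transition matrix is at distance at most $5\sqrt2/8<1$ from
$J$~\cite{GG81,HLW06}. Its rotation map applies one of eight explicit affine maps,
which come in inverse pairs. Take $m=2^{\lfloor t/2\rfloor}$. If $t$ is even, double
every edge. If $t$ is odd, take the tensor product with the two-vertex complete graph
with loops. Either way we get a $16$-regular graph on $2^t$ vertices with the same
spectral bound. Now raise it to a power $O(\log(1/\lambda))$ that depends only on
$\lambda$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:bias}]
Small-bias strings were introduced in~\cite{NN93}; we use the powering construction
of~\cite{AGHP92}. Choose $\xi,\zeta$ uniformly from a binary field of size
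$\Theta(t/\lambda)$, and let the $j$th bit be the inner product modulo $2$ of $\xi^j$
and $\zeta$. This has the stated seed length and space bound.

The operator $f\mapsto\E_of(\,\cdot\oplus o)$ fixes constants. It multiplies every
other Fourier character by a number of absolute value at most $\lambda$. By Parseval's
identity, $\E_z(\E_of(z\oplus o)-\E f)^2\le\lambda^2$. The first inequality follows by
Cauchy--Schwarz, and the second follows from the first because $|f'|\le1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:hash}]
Work in a field of size $2^q$, whose elements we also regard as integers in $[0,2^q)$.
Choose a uniform element $\xi$ and a uniform polynomial $P$ of degree at most $3$. For
a name $u$ with bits $u_j$, let
\[
\pi(u)=\sum_ju_j\xi^j,\qquad h(u)=1+\bigl(P(\pi(u))\bmod B\bigr).
\]
We pad all names to a common length. The function can be evaluated in space $O(q+L)$ by
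reading $u$ one bit at a time.

On a given set of at most $K$ names, $\pi$ fails to be injective with probability
$O(K^2\log n)/2^q$. When it is injective, the values $P(\pi(u))$ are uniform and
$4$-wise independent. For each $u$ with $P(\pi(u))\ge B\lfloor2^q/B\rfloor$, replace
$h(u)$ by an independent uniform element of $[B]$. The resulting family is exactly
uniform and $4$-wise independent, and a replacement occurs with probability at most
$KB/2^q$. Some $q=O(\log(KB/\delta)+L)$ makes the total error at most $\delta$.
\end{proof}

\end{document}
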